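\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Hom}{\operatorname{Hom}}
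\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\disc}{\mathrm{disc}}

\begin{document}

\title[Theta lifts in coherent cohomology]
{Non-vanishing and exhaustion results for theta lifts\\
from orthogonal groups in coherent cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Holomorphic Siegel modular forms of singular weight are theta series of
positive definite quadratic forms. We extend this to higher coherent
cohomology, where indefinite forms appear. Let $F$ be a totally real field of
degree $d$ and let $n\geq 6k+13$. In degrees below $d(n-2k+1)$, the weight $k$
coherent cohomology of the Hilbert--Siegel varieties of genus $n$ over $F$ is
the direct sum of the theta lifts of the Betti cohomology of the orthogonal
groups of quadratic spaces of dimension $2k$, with an explicit shift of degree.
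For $d\geq2$ this realizes, on an algebraic variety, the whole cohomology of
every congruence hyperbolic $(2k-1)$-manifold defined by a quadratic form over
$F$. For square-integrable classes we obtain an exhaustion theorem in a range
of degrees which is quadratic in $n$.
\end{abstract}

\maketitle


\section{Introduction}\label{S:intro}


Let $F$ be a totally real field of degree $d$, and let $X$ be a quadratic space
over $F$ of even dimension $2k\geq2$. Theta lifting carries automorphic
representations of $\OO(X)$ to the symplectic group $\Sp(n)$ of rank $n$.
Roberts \cite{Rob} and Takeda \cite{Tak} gave local-global criteria for such a
lift to be non-zero, and these were later extended by Yamana \cite{Yam} and by
Gan, Qiu and Takeda \cite{GQT}. One of the main reasons for wanting
non-vanishing is that $\Sp(n)$ has a Shimura variety, while $\OO(X)$ usually
has none. The model is the work of Harris, Soudry and Taylor \cite{HST}, where
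cohomology classes of Bianchi manifolds are lifted to Siegel modular forms of
genus $2$, and so become accessible to algebraic geometry.

This suggests two questions in arbitrary rank. Which Betti classes of $\OO(X)$
have a non-zero lift to the coherent cohomology of the Shimura variety? And how
much of the coherent cohomology is obtained in this way? We answer both when
$n$ is large compared with $k$, in an explicit range of degrees.

For a neat compact open subgroup $U\subset\Sp(n,\A_f)$ let $\Sh_U$ be the
Hilbert--Siegel variety of level $U$ over $\C$, let $\overline{\Sh}_U$ be a
smooth toroidal compactification, and let $\cL$ be the Hodge line bundle. Put
\[
   H^j(k)=\varinjlim_U H^j(\overline{\Sh}_U,\cL^k).
\]
This is a representation of $\Sp(n,\A_f)$. It receives a natural map from the
space $H^j_{(2)}(k)$ of square-integrable harmonic classes.

Let $(p_v,q_v)$ be the signature of $X$ at a real place $v$, and set
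\[
   q(X)=\sum_{v|\infty}q_v,\qquad
   N(X)=\sum_{v|\infty}\Big(nq_v-\frac{q_v(q_v-1)}{2}\Big).
\]
For anisotropic $X$ we write $H^i(X)$ for the $i$-th Betti cohomology of the
tower of congruence manifolds of $\OO(X)$, with a twist by signs that is
specified in Section \ref{S:notation}. It is a direct sum of irreducible
unitary representations of $\OO(X,\A_f)$. Replacing each of them by the tensor
product of its local theta lifts, we get a representation $\theta_n(H^i(X))$
of $\Sp(n,\A_f)$. For $n>2k$ no constituent is lost in this process. Our
non-vanishing result is

\begin{thm}\label{T:nonvanishing}
Let $X$ be anisotropic of dimension $2k$ and let $n>2k$. For every $i$, the
representation $\theta_n(H^i(X))$ is a direct summand of
$H^{N(X)-i}_{(2)}(k)$. If $N(X)-i\leq d(n-k)$, this summand injects into
$H^{N(X)-i}(k)$.
\end{thm}

The last condition holds for all $i$ when $q(X)<d$ and $n\geq dk$. Our main
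theorem says that in low degree there is nothing else.

\begin{thm}\label{T:main}
Assume $k\geq1$, $n\geq 6k+13$ and $j<d(n-2k+1)$. Then there is an isomorphism
of $\Sp(n,\A_f)$-modules
\[
   \varinjlim_U H^j(\Sh_U,\cL^k)\;=\;H^j(k)\;\cong\;
   \bigoplus_X\theta_n\big(H^{N(X)-j}(X)\big),
\]
where $X$ runs over the isometry classes of quadratic spaces over $F$ with
$\dim X=2k$ and $q(X)<d$.
\end{thm}

The group on the left is the Zariski cohomology of the open variety. Each $X$
in the sum is positive definite at some real place, and so is anisotropic. For
$j=0$ only the totally positive $X$ contribute, and the statement is the theorem
of Resnikoff, Freitag and Howe on singular modular forms
\cite{Res,Fre,How81}. The next spaces to contribute are those with $q(X)=1$.
Their congruence manifolds are the arithmetic hyperbolic manifolds of simplest
type.

\begin{cor}\label{C:hyperbolic}
Assume $d\geq2$ and $n\geq6k+13$. Then $H^j(k)=0$ for $0<j\leq n-2k$, and for
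$0\leq i\leq 2k-1$
\[
   H^{n-i}(k)\cong\bigoplus_X\theta_n\big(H^i(X)\big),
\]
where $X$ runs over the spaces of signature $(2k-1,1)$ at one real place and
$(2k,0)$ at the others. Each $H^i(X)$ is determined, as a representation of
$\OO(X,\A_f)$, by the representation $H^{n-i}(k)$.
\end{cor}

In higher degrees one must allow larger quadratic spaces and non-trivial
coefficients. The next theorem covers about one sixth of all degrees when $n$
is large.

\begin{thm}\label{T:L2}
Assume $k\geq1$ and $0\leq 12j\leq dn(n-6k-1)$. Let $\pi$ be an irreducible
square-integrable automorphic representation which contributes to
$H^j_{(2)}(k)$. Then $\pi\cong\otimes_v\theta_n(\sigma_v)$ for an automorphic
representation $\sigma$ of $\OO(X,\A)$, where $\dim X=2k+2e<n$ with $e\geq0$.
At each real place, the restriction of $\sigma_v$ to the identity component is
cohomological for the highest weight $(b,\dots,b,0,\dots,0)$, in which
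$b=n-2k-e+1$ is repeated $e$ times.
\end{thm}

We comment on related work. The global lifting we use is the theory of
representations of low rank, due to Howe \cite{How81,How82} and J.-S. Li
\cite{Li89a,Li89b,Li97}. Theta lifts have been used to construct Betti classes
by Kudla and Millson \cite{KM} and by Li \cite{Li92}. They have been used to
exhaust holomorphic forms of small weight by Weissauer \cite{Wei}, and Betti
classes of low degree by Bergeron, Millson and M{\oe}glin \cite{BMM}. Our
comparison with square-integrable classes is a coherent analogue of Borel's
\cite{Bor}, and rests on a boundary computation of the kind made by Harris and
Zucker \cite{HZ}. What we add is local: an identity between two cohomology
theories on the two members of the dual pair (Proposition \ref{P:local}), and a
classification of the unitary representations that have coherent cohomology in
low degree (Section \ref{S:low}). The infinitesimal character on $\Sp(n)$ is
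singular, so the classification of Vogan and Zuckerman \cite{VZ} does not apply
there. Arthur's endoscopic classification is not used.

The results fall short of a complete answer to the two questions. They concern
complex coefficients only, and say nothing about torsion classes. The exhaustion
theorem is proved for $n\geq6k+13$, not for all singular weights $k<n/2$. For
$F=\Q$ the range of Theorem \ref{T:main} ends just before the first indefinite
space appears.

In Section \ref{S:notation} we fix notation and state the results that we
quote. Section \ref{S:lifting} contains the proof of Theorem
\ref{T:nonvanishing}. Section \ref{S:low} treats unitary representations with
cohomology in low degree. Theorem \ref{T:main} and its corollary are proved in
Section \ref{S:main}, and Theorem \ref{T:L2} in Appendix \ref{S:L2}.


\section{Notations and Preliminaries}\label{S:notation}


We write $\A$ and $\A_f$ for the adeles and the finite adeles of $F$. Theta
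lifts are taken with respect to an additive character which is
$x\mapsto e^{2\pi\sqrt{-1}\,x}$ at each real place, and $\OO(X)$ acts linearly
in the Schr\"odinger model. A unitary representation of a real group is
identified with its Harish-Chandra module. Casimir operators are formed with
$\frac12\tr(AB)$ in the standard representation, so that they act by
$|\chi|^2-|\rho|^2$ on a module of infinitesimal character $\chi$. From now on
$k\geq1$ and $n>2k$.

For a partition $\lambda$ we denote the size by $|\lambda|$, the transpose by
$\lambda'$ and the Schur functor by $S_\lambda$. The content of the box in row
$r$ and column $t$ is $t-r$, and $\ct(\lambda)$ is the sum of the contents of
the boxes of $\lambda$.

Let $K=\UU(n)\subset\Sp(n,\R)$, and write the complexified Lie algebra as
$\fg=\fk\oplus\fp^+\oplus\fp^-$, where $\fp^+\cong\Sym^2\C^n$. Put
$\fh=\fk\oplus\fp^-$, and let $\C_k$ be the $(\fh,K)$-module $\det^k$. For a
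$(\fg,K)$-module $\pi$ we set
\[
   H^j(\pi)=H^j(\fh,K;\pi\otimes\C_{-k}).
\]
The cochains are $\Hom_K(\bigwedge^j\fp^-\otimes\C_k,\pi)$. The same notation is
used for $\Sp(n,F\otimes\R)$, with the product of these objects over the real
places. By \cite[I.5]{Mac},
\begin{equation}\label{E:wedge}
   {\textstyle\bigwedge^j}\fp^-=\bigoplus_{\lambda\in\Lambda_j}S_\lambda(\C^n)^\vee,
\end{equation}
where $\Lambda_j$ is the set of partitions of $2j$ with at most $n$ rows whose
Frobenius symbol has the form $(a_1+1,\dots,a_r+1\,|\,a_1,\dots,a_r)$. For
$\lambda\in\Lambda_j$ we have $\sum(a_s+1)=j$, and hence
\begin{equation}\label{E:content}
   \ct(\lambda)=j,\qquad \lambda_1'\leq j.
\end{equation}

\begin{prop}[\cite{CO}, {\cite[\S4]{Har}}]\label{P:Hodge}
Let $\pi$ be an irreducible unitary representation of $\Sp(n,\R)$. If the
Casimir operator acts on $\pi$ by $nk(k-n-1)$, then
$H^j(\pi)=\Hom_K(\bigwedge^j\fp^-\otimes\C_k,\pi)$. Otherwise $H^j(\pi)=0$. If
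some $H^j(\pi)$ is non-zero, then $\pi$ has infinitesimal character
$\chi_k=(k-1,k-2,\dots,k-n)$.
\end{prop}

Let $\cA$ be the space of automorphic forms on $\Sp(n,\A)$ with generalized
infinitesimal character $\chi_k$ at every real place. Let $\cA^2$ be the
subspace of square-integrable forms, and put $H^j_{(2)}(k)=H^j(\cA^2)$.

\begin{prop}\label{P:coherent}\hfill
\begin{enumerate}
\item {\rm(Su \cite{Su})} There is an $\Sp(n,\A_f)$-equivariant isomorphism
$H^j(k)\cong H^j(\cA)$.
\item {\rm(Lan \cite{Lan})} The restriction
$H^j(\overline{\Sh}_U,\cL^k)\to H^j(\Sh_U,\cL^k)$ is bijective for $j<dn-1$.
\item {\rm(Franke \cite[Theorem 14]{Fra})} The module $\cA/\cA^2$ has a finite
filtration whose quotients are direct summands of direct sums of normalized
induced representations
\[
   \Ind_{P(\A)}^{\Sp(n,\A)}\big(\tau\otimes e^{\nu}\otimes\C[\mathfrak a_P]\big).
\]
Here $P$ is a proper parabolic subgroup, $\tau$ is a unitary discrete
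automorphic representation of its Levi factor, $\operatorname{Re}\nu$ lies in
the closed positive chamber, and the Levi factor acts by translations on the
space $\C[\mathfrak a_P]$ of polynomials.
\end{enumerate}
\end{prop}

In (1) we have dropped the other generalized infinitesimal characters, which
do not contribute by \cite{CO}. In (2), $dn$ is the codimension of the boundary
of the minimal compactification.

Next we recall the notion of rank. Let $\pi$ be an irreducible unitary
representation of $\Sp(n,F_v)$. Its restriction to the unipotent radical of the
Siegel parabolic has a spectral measure on the space of symmetric $n\times n$
matrices. By \cite{How82} this measure is concentrated on the matrices of a
single rank, called the rank of $\pi$. We call $\pi$ singular if its rank is
less than $n$.

\begin{prop}\label{P:rank}\hfill
\begin{enumerate}
\item {\rm(\cite{How82,Li89a,Li89b})} The map
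$(X_v,\sigma)\mapsto\theta_n(\sigma)$ is a bijection from the pairs formed by a
quadratic space $X_v$ of even dimension $m<n$ and an irreducible unitary
representation $\sigma$ of $\OO(X_v)$ onto the singular irreducible unitary
representations of $\Sp(n,F_v)$.
\item {\rm(\cite[Theorem A]{LM}, \cite{Prz})} If $v$ is real, then for such a
pair the maximal $\sigma$-isotypic quotient of the Fock model is
$\sigma\otimes\theta_n(\sigma)$. The infinitesimal character of
$\theta_n(\sigma)$ is obtained from that of $\sigma$ by adjoining
$1,2,\dots,n-\frac m2$.
\item {\rm(\cite{How81,Li97})} Let $\pi$ be an irreducible square-integrable
automorphic representation of $\Sp(n,\A)$ with one singular local component.
Then $\pi\cong\theta_n(\sigma):=\otimes_v\theta_n(\sigma_v)$ for a unique
quadratic space $X$ over $F$ of even dimension less than $n$ and a unique
irreducible unitary representation $\sigma$ of $\OO(X,\A)$. For every such pair
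$(X,\sigma)$,
\[
   m_{\disc}(\sigma)\leq m_{\disc}(\theta_n(\sigma))\leq m(\sigma),
\]
where $m_{\disc}$ is the multiplicity in the discrete spectrum and $m$ is the
multiplicity as a submodule of the space of automorphic forms.
\end{enumerate}
\end{prop}

If $X$ is anisotropic, the three multiplicities are equal.

Finally we define $H^i(X)$. For the real group $\OO(p,q)$ we write $\fo$ for
the complexified Lie algebra and put $L=\OO(p)\times\OO(q)$. Let $\epsilon$ be
the quadratic character of $\OO(p,q)$ whose restriction to $L$ is
$1\otimes\det^{n+1-q}$. Let $D_X$ be the symmetric space of
$\OO(X,F\otimes\R)$, and let $\epsilon_X$ be the product of the characters
$\epsilon$ over the real places. For anisotropic $X$ we put
\[
   H^i(X)=\varinjlim_{U'}H^i\big(\OO(X,F)\backslash(D_X\times\OO(X,\A_f)/U'),\,
   \epsilon_X\big).
\]
The character $\epsilon_X$ is trivial on small congruence subgroups, so it
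affects only the Hecke action. Matsushima's formula \cite[VII]{BW} reads
\begin{equation}\label{E:Matsushima}
   H^i(X)=\bigoplus_\sigma m(\sigma)\,
   H^i(\fo_\infty,L_\infty;\sigma_\infty\otimes\epsilon_X)\otimes\sigma_f .
\end{equation}


\section{Theta lifting into coherent cohomology}\label{S:lifting}


Theorem \ref{T:nonvanishing} rests on the following two propositions, which
are proved in the two subsections below.

\begin{prop}\label{P:local}
Let $p+q=2k$ and let $\sigma$ be an irreducible unitary representation of
$\OO(p,q)$. If $i+j=nq-\frac{q(q-1)}2$, then
\[
   H^j(\theta_n(\sigma))\cong H^i(\fo,L;\sigma\otimes\epsilon).
\]
\end{prop}

\begin{prop}\label{P:Eisenstein}
The map $H^j_{(2)}(k)\to H^j(k)$ is bijective for $j<d(n-k)$ and injective for
$j=d(n-k)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T:nonvanishing}]
Let $\cA^2_X$ be the sum of the irreducible submodules of $\cA^2$ of the form
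$\theta_n(\sigma)$ with $\sigma$ a representation of $\OO(X,\A)$. It is a
direct summand of $\cA^2$. By Proposition \ref{P:rank}, distinct $\sigma$ have
distinct lifts, and $\theta_n(\sigma)$ has multiplicity $m(\sigma)$ in the
discrete spectrum. The lifts whose infinitesimal character is not $\chi_k$ have
no cohomology. So Proposition \ref{P:local}, the K\"unneth formula and
\eqref{E:Matsushima} give
\begin{equation}\label{E:summand}
   H^j(\cA^2_X)=\bigoplus_\sigma m(\sigma)\,
   H^j(\theta_n(\sigma_\infty))\otimes\theta_n(\sigma_f)
   \cong\theta_n\big(H^{N(X)-j}(X)\big).
\end{equation}
The second assertion follows from Proposition \ref{P:Eisenstein}.
\end{proof}


\subsection{Some lemmas on $K$-types}


In this subsection $m=p+q$ is even and less than $n$, and $\sigma$ is an
irreducible unitary representation of $\OO(p,q)$. For partitions $\alpha$ and
$\beta$ with at most $p$ and $q$ rows respectively, let $E_{\alpha,\beta}$ be
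the representation of $K$ of highest weight
\[
   \big(\tfrac{p-q}2,\dots,\tfrac{p-q}2\big)
   +(\alpha_1,\dots,\alpha_p,0,\dots,0,-\beta_q,\dots,-\beta_1),
\]
and put $\tau_{\alpha,\beta}=S_\alpha(\C^p)\otimes S_\beta(\C^q)$. The next
lemma is a standard see-saw argument; compare \cite{How89,LM}.

\begin{lemma}\label{L:Ktypes}
Every $K$-type of $\theta_n(\sigma)$ is of the form $E_{\alpha,\beta}$. The
multiplicity of $E_{\alpha,\beta}$ is
$\dim\Hom_L(\tau_{\alpha,\beta},\sigma)$.
\end{lemma}

\begin{proof}
Under the dual pair $(K,\UU(p,q))$ the Fock model decomposes as
$\cP=\bigoplus E_{\alpha,\beta}\otimes M_{\alpha,\beta}$; see \cite{KV,How89}.
Since $n\geq p+q$, the space $\cP$ is the tensor product of the $K$-invariants
and the $K$-harmonics. Thus $M_{\alpha,\beta}$ is a full generalized Verma
module for $\mathfrak{gl}_m$. It is induced from the parabolic subalgebra with
Levi factor $\mathfrak{gl}_p\oplus\mathfrak{gl}_q$, and the inducing
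representation restricts to $\tau_{\alpha,\beta}$ on $L$. This parabolic
subalgebra and $\fo$ together span $\mathfrak{gl}_m$, and they meet in the
complexified Lie algebra $\mathfrak l$ of $L$. By the
Poincar\'e--Birkhoff--Witt theorem,
$M_{\alpha,\beta}\cong U(\fo)\otimes_{U(\mathfrak l)}\tau_{\alpha,\beta}$. Hence
$\Hom_{\fo,L}(M_{\alpha,\beta},\sigma)=\Hom_L(\tau_{\alpha,\beta},\sigma)$. Now
apply Proposition \ref{P:rank}(2).
\end{proof}

Put $c=k-\frac{p-q}2$. For $\lambda\in\Lambda_j$ the highest weight of
$S_\lambda(\C^n)^\vee\otimes\C_k$ is $(k-\lambda_n,\dots,k-\lambda_1)$.
Comparing highest weights, we obtain

\begin{lemma}\label{L:shape}
The representation $S_\lambda(\C^n)^\vee\otimes\C_k$ is of the form
$E_{\alpha,\beta}$ if and only if $\lambda_{q+1}=\dots=\lambda_{n-p}=c$. In this
case $c\geq0$, and
\[
   \alpha_r=c-\lambda_{n+1-r}\quad(r\leq p),\qquad
   \beta_r=\lambda_r-c\quad(r\leq q).
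\]
\end{lemma}

In other words, $\lambda$ is obtained from the rectangle with $n$ rows and $c$
columns by attaching $\beta$ on the right and removing $\alpha$, rotated by a
half turn, from the lower right corner.

\begin{proof}[Proof of Proposition \ref{P:local}]
Here $m=2k$, so $c=q$. By Proposition \ref{P:rank}(2), the Casimir eigenvalue
of $\theta_n(\sigma)$ exceeds that of $\sigma$ by $nk(k-n-1)$. If the eigenvalue
of $\sigma$ is non-zero, then both sides vanish, by Proposition \ref{P:Hodge}
and \cite[II.3.1]{BW}. Assume that it is zero. The same references show that
both sides equal their spaces of cochains.

Let $\lambda\in\Lambda_j$ be as in Lemma \ref{L:shape}. Since
$\lambda_{q+1}=q$, its diagonal has exactly $q$ boxes. So $\lambda$ is
determined by its first $q$ columns, through the relations
$\lambda_r=\lambda_r'+1$ for $r\leq q$. These columns have lengths
$\lambda_r'=n-\alpha'_{q+1-r}$. As $n-p>q$, every partition $\alpha$ with at
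most $p$ rows and at most $q$ columns arises from exactly one $j$ and one
$\lambda$. We have
\[
   \beta_r=n+1-q-\alpha'_{q+1-r}\qquad(r\leq q),
\]
so $S_\beta(\C^q)\cong S_{\alpha'}(\C^q)^\vee\otimes\det^{n+1-q}$. Moreover
\[
   2j=nq-|\alpha|+|\beta|=2nq-q(q-1)-2|\alpha|,
\]
that is, $|\alpha|=i$. Representations of $\OO(q)$ are self-dual, so Cauchy's
formula gives an isomorphism of $L$-modules
\[
   \bigoplus_{\lambda}\tau_{\alpha,\beta}\cong
   \bigoplus_{|\alpha|=i}S_\alpha(\C^p)\otimes S_{\alpha'}(\C^q)\otimes\epsilon
   \cong{\textstyle\bigwedge^i}(\C^p\otimes\C^q)\otimes\epsilon .
\]
Since $\fo/\mathfrak l\cong\C^p\otimes\C^q$, it follows from \eqref{E:wedge}
and Lemma \ref{L:Ktypes} that the two spaces of cochains have the same
dimension.
\end{proof}


\subsection{The cohomology of induced representations}


In this subsection $\fg$, $\fh$ and $K$ refer to $G=\Sp(n,F\otimes\R)$. Let
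$e_1,\dots,e_n,f_1,\dots,f_n$ be the standard symplectic basis and let
$1\leq a\leq n$. Let $Q\subset G$ be the stabilizer of
$Y=\langle e_1,\dots,e_a\rangle$, with Levi factor $M$. Let $A$ be the central
element of the Lie algebra of $M$ which, at every real place, acts by $1$ on
$e_1,\dots,e_a$, by $-1$ on $f_1,\dots,f_a$ and by $0$ on the other basis
vectors.

\begin{lemma}\label{L:induced}
Let $W$ be a smooth representation of $M$ on which $A$ acts locally finitely,
with eigenvalues of non-negative real part. Let $I$ be the space of $K$-finite
vectors in the normalized induction $\Ind_Q^GW$. Then $H^j(I)=0$ for
$j<d(n-k)$.
\end{lemma}

\begin{proof}
Put $K_M=K\cap Q$ and $\fs=\fh\cap\fq$. Since $\fg=\fk+\fq$, we have
$\fs/\fk_M\cong\fh/\fk$. Evaluation at $1$ is an $(\fs,K_M)$-homomorphism
$I\to W\otimes\delta_Q^{1/2}$. It induces a map of complexes
\[
   \Hom_K\big({\textstyle\bigwedge^j}(\fh/\fk)\otimes\C_k,\,I\big)\longrightarrow
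   \Hom_{K_M}\big({\textstyle\bigwedge^j}(\fs/\fk_M)\otimes\C_k,\,
   W\otimes\delta_Q^{1/2}\big),
\]
which is bijective by Frobenius reciprocity. We work with the complex on the
right.

At each place $\fh$ is the stabilizer of the complex Lagrangian spanned by the
vectors $e_r+\sqrt{-1}f_r$, for a suitable choice of $\sqrt{-1}$. Let $Y^*$ be
the span of the first $a$ of these vectors. Let $Z\in\fg$ act at each place by
$1$ on $Y$, by $-1$ on $Y^*$ and by $0$ on $e_r,f_r$ for $r>a$. Then $Z$ lies in
$\fs$ and commutes with $K_M$, and $Z-A$ lies in the nilradical of $\fq$. By
Cartan's formula, the action of $Z$ on the complex is homotopic to zero.

We compute the eigenvalues of this action. On $\fq$ the eigenvalues of
$\operatorname{ad}Z$ are $0,1,2$. An eigenvector with eigenvalue $2$ maps $Y^*$
non-trivially into $Y$, so it does not lie in $\fh$. Hence the eigenvalues of
$Z$ on $\bigwedge^j(\fs/\fk_M)$ are integers between $0$ and $j$. On
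$\delta_Q^{1/2}$ the element $Z$ acts by $da(2n-a+1)/2$. To find its action on
$\C_k$, let $\phi$ be the function on $G$ attached in weight $k$ to the constant
function $1$ on the Siegel upper half space. It transforms by $\C_k$ under
right differentiation by $\fh$. It is left invariant under the unipotent
radical of $Q$, and $\phi(\exp tA)=e^{dakt}$. So $(Z\phi)(1)=(A\phi)(1)=dak$,
and $Z$ acts on $\C_k$ by $dak$.

Thus $Z$ acts locally finitely on the cochains of degree $j$, and the real
parts of its eigenvalues are at least
\[
   da\Big(n-k-\frac{a-1}2\Big)-j
   =d(n-k)-j+d(a-1)\Big(n-k-\frac a2\Big).
\]
This is positive for $j<d(n-k)$, because $a\leq n$ and $n>2k$. In these degrees
$Z$ is bijective on the cocycles and zero on the cohomology, so the cohomology
vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Eisenstein}]
Consider one of the induced representations in Proposition
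\ref{P:coherent}(3), with $P$ standard. Choose a maximal parabolic subgroup
containing $P$ and induce in stages. As a $(\fg,K)$-module, the representation
is then a direct limit of modules $I$ as in Lemma \ref{L:induced}. Indeed, $A$
acts by an imaginary scalar on $\tau$, by a scalar of non-negative real part on
$e^\nu$, and locally nilpotently on $\C[\mathfrak a_P]$. Hence
$H^j(\cA/\cA^2)=0$ for $j<d(n-k)$. The proposition follows from the long exact
sequence and Proposition \ref{P:coherent}(1).
\end{proof}


\section{Unitary representations with cohomology in low degree}\label{S:low}


In this section $\pi$ is an irreducible unitary representation of $\Sp(n,\R)$
with $H^j(\pi)\neq0$. By Proposition \ref{P:Hodge} and \eqref{E:wedge} we may
fix $\lambda\in\Lambda_j$ such that $\pi$ contains the $K$-type
$E=S_\lambda(\C^n)^\vee\otimes\C_k$. We first show that $\pi$ is singular when
$j$ is small, and then determine the quadratic space from which it comes.


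\subsection{A bound for the rank}


That large rank forces fast decay of matrix coefficients is an idea of Howe
\cite{How82}. We use an infinitesimal form of it.

\begin{prop}\label{P:singular}
If $12j\leq n(n-6k-1)$, then $\pi$ is singular.
\end{prop}

\begin{proof}
Let $\fp_0$ be the space of symmetric matrices in the real Lie algebra of
$\Sp(n,\R)$. It has dimension $n(n+1)$. Let $w_1,\dots,w_s$ be an orthonormal
basis of a copy of $E$ in $\pi$, and consider the unit vector
$w=s^{-1/2}(w_1,\dots,w_s)$ of $\pi^{\oplus s}$.

By \eqref{E:content}, the Casimir operator of $K$ acts on $E$ by
\[
   nk^2-2k|\lambda|+n|\lambda|+2\ct(\lambda)=nk^2+2j(n+1-2k).
\]
The Casimir operator of $\fg$ acts by $nk^2-kn(n+1)$. Taking the difference, we
find
\begin{equation}\label{E:energy}
   \mathcal E:=\sum_B\|Bw\|^2=kn(n+1)+2j(n+1-2k)\leq(n+1)(kn+2j),
\end{equation}
where $B$ runs over an orthonormal basis of $\fp_0$. The quadratic form
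$B\mapsto\|Bw\|^2$ is $K$-invariant and $\fp_0$ is irreducible. So
$\|Bw\|^2=\mathcal E/(n(n+1))$ for every unit vector $B\in\fp_0$.

Let $S=\SL(n,\R)$, embedded in the Siegel Levi subgroup, and let $\fp_S$ be the
intersection of its Lie algebra with $\fp_0$. Its dimension is less than
$n(n+1)/2$. Summing over an orthonormal basis of $\fp_S$, we get
\begin{equation}\label{E:half}
   \sum_{B\in\fp_S}\|Bw\|^2<\mathcal E/2 .
\end{equation}

Suppose now that $\pi$ has rank $n$. Then its spectral measure is concentrated
on the open $\GL(n,\R)$-orbits in the space $\Sym_n(\R)$ of symmetric
matrices. By Mackey's imprimitivity theorem it is absolutely continuous with
respect to Lebesgue measure. For $u\in\pi^{\oplus s}$ let
$|u|\in L^2(\Sym_n(\R))$ be the square root of the density of the spectral
measure of $u$. The map $u\mapsto|u|$ preserves norms, does not increase
distances, and commutes with $S$. Therefore $f=|w|$ is a unit vector in the
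domain of each $B\in\fp_S$, and $\|Bf\|\leq\|Bw\|$. Also $f$ is fixed by
$\SO(n)$, since the spectral measure of $w$ does not depend on the choice of
the basis $w_1,\dots,w_s$.

As a representation of $S$, the space $L^2(\Sym_n(\R))$ is a direct integral of
the spaces $L^2(S/\SO(r,n-r))$, and these are tempered by the criterion of
Benoist and Kobayashi \cite{BK}. The criterion asks that, for each hyperbolic
element of $\mathfrak{so}(r,n-r)$, the sum of the absolute values of its
eigenvalues on that Lie algebra be at most the same sum on the complement in
$\mathfrak{sl}_n$. If the element has eigenvalues $x_1,\dots,x_n$ on $\R^n$,
the two sums are $\sum_{a<b}|x_a+x_b|$ and $\sum_{a\leq b}|x_a+x_b|$, so the
criterion is met.

It follows that $f$ lies in a direct integral of spherical unitary principal
series. On each of these, minus the Casimir eigenvalue is at least
$|\rho_S|^2=n(n^2-1)/12$. Hence
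\[
   \sum_{B\in\fp_S}\|Bw\|^2\geq\sum_{B\in\fp_S}\|Bf\|^2\geq\frac{n(n^2-1)}{12}.
\]
With \eqref{E:energy} and \eqref{E:half} this gives $kn+2j>n(n-1)/6$, contrary
to the hypothesis.
\end{proof}


\subsection{Determination of the quadratic space}


Assume now that $\pi$ is singular. Then $\pi=\theta_n(\sigma)$ for an
irreducible unitary representation $\sigma$ of some $\OO(p,q)$ with $m=p+q<n$
even. Put $e=\frac m2-k$ and $c=k-\frac{p-q}2$, so that
\begin{equation}\label{E:pq}
   p=2k+e-c,\qquad q=e+c .
\end{equation}
By Lemmas \ref{L:Ktypes} and \ref{L:shape}, we have $E=E_{\alpha,\beta}$, and
$\sigma$ shares an $L$-type with $\tau_{\alpha,\beta}$.

\begin{lemma}\label{L:infinitesimal}
We have $e\geq0$, and the infinitesimal character of $\sigma$ is
\[
   (n-k,\,n-k-1,\,\dots,\,n-k-e+1,\;k-1,\,k-2,\,\dots,\,0).
\]
Its Casimir eigenvalue is $en(n-2k-e+1)$.
\end{lemma}

\begin{proof}
The absolute values of the entries of $\chi_k$ are $0,\dots,k-1$ together with
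$1,\dots,n-k$, and the largest is $n-k$. By Proposition \ref{P:rank}(2), the
infinitesimal character of $\sigma$ is obtained by deleting $1,\dots,n-k-e$.
This gives the first two assertions. As $\rho=(k+e-1,\dots,1,0)$, the Casimir
eigenvalue is
\[
   \sum_{r=1}^e\big((n-k-r+1)^2-(k+r-1)^2\big)=en(n-2k-e+1).\qedhere
\]
\end{proof}

The unitarity of $\sigma$ gives the key inequality.

\begin{lemma}\label{L:inequality}
We have
\[
   (e-c)\big(n(n+1-e-2k)-2j\big)\leq 2knc-(2n+2-m)|\alpha| .
\]
\end{lemma}

\begin{proof}
On $(\C^p)^{\otimes s}$ the Casimir operator of $\OO(p)$ equals
$(p-1)s+2\sum_{a<b}(P_{ab}-C_{ab})$. Here $P_{ab}$ exchanges two factors, and
$C_{ab}$ is $p$ times the orthogonal projection of those two factors onto the
invariant line. The $C_{ab}$ are positive semidefinite, and $\sum P_{ab}$ acts
on the $S_\alpha$-isotypic part by $\ct(\alpha)$. The same applies to $\OO(q)$.
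So the Casimir eigenvalues of $L$ on $\tau_{\alpha,\beta}$ are at most
\[
   R=(p-1)|\alpha|+(q-1)|\beta|+2\ct(\alpha)+2\ct(\beta).
\]
The Casimir eigenvalue of a unitary representation is at most that of any of
its $L$-types, the difference being a sum of squares as in \eqref{E:energy}.
Hence Lemma \ref{L:infinitesimal} gives $en(n-2k-e+1)\leq R$.

To compute $R$, we use the description of $\lambda$ that follows Lemma
\ref{L:shape}. The contents of the rectangle add up to $nc(c-n)/2$. A box of
$\beta$ of content $x$ has content $c+x$ in $\lambda$. A box of $\alpha$ of
content $x$ corresponds to a removed box of content $c-n-x$. So
$|\lambda|=2j$ and $\ct(\lambda)=j$ become
\begin{align*}
   2j&=nc-|\alpha|+|\beta|,\\
   j&=\tfrac12nc(c-n)+(n-c)|\alpha|+c|\beta|+\ct(\alpha)+\ct(\beta).
\end{align*}
Eliminating $|\beta|$ and the contents, and using \eqref{E:pq}, we find
\[
   R=nc(n+1-e)+2j(e-c)-(2n+2-m)|\alpha| .
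\]
The lemma follows on rearranging $en(n-2k-e+1)\leq R$.
\end{proof}

\begin{prop}\label{P:gap}
Assume $n\geq6k+13$. Let $\pi$ be an irreducible unitary representation of
$\Sp(n,\R)$ with $H^j(\pi)\neq0$ for some $j\leq n-2k$. Then $j=0$, and $\pi$ is
a theta lift from $\OO(2k,0)$.
\end{prop}

\begin{proof}
We have $12j\leq12n\leq n(n-6k-1)$. So $\pi$ is singular by Proposition
\ref{P:singular}, and the two lemmas above apply. Since $2k+2e\leq n-1$, we have
$n+1-e-2k\geq\frac{n+3}2-k\geq2$. Therefore
\begin{equation}\label{E:positive}
   n(n+1-e-2k)-2j>0 .
\end{equation}

Suppose that $c\geq1$. By \eqref{E:content}, $\lambda$ has at most $n-2k$
non-empty rows. So the last $2k$ rows of the rectangle have been removed
entirely, and $\alpha$ has at least $2k$ rows of length $c$. This gives
$p\geq2k$ and $|\alpha|\geq2kc$. The right side of Lemma \ref{L:inequality} is
then at most $2kc(m-n-2)$, which is negative. By \eqref{E:positive} we get
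$e<c$. But then $p<2k$ by \eqref{E:pq}, a contradiction.

Thus $c=0$, and $\alpha$ is empty. Now Lemma \ref{L:inequality} and
\eqref{E:positive} give $e\leq0$, so $e=0$ and $(p,q)=(2k,0)$. Then $\beta$ is
empty as well, and $j=0$.
\end{proof}


\section{Proof of Theorem \ref{T:main} and Corollary \ref{C:hyperbolic}}
\label{S:main}


Proposition \ref{P:gap} will be applied at just one real place. The global
theory of rank then controls all the other places, where the degree may be
large.

\begin{proof}[Proof of Theorem \ref{T:main}]
Since $j<d(n-2k+1)\leq dn-1$, the first equality is Proposition
\ref{P:coherent}(2). Since $d(n-2k+1)\leq d(n-k)$, Proposition
\ref{P:Eisenstein} and the K\"unneth formula give
\[
   H^j(k)\cong\bigoplus_\pi m_{\disc}(\pi)\bigoplus_{\sum j_v=j}\;
   \Big(\bigotimes_{v|\infty}H^{j_v}(\pi_v)\Big)\otimes\pi_f .
\]
Let $\pi$ and $(j_v)$ give a non-zero term. There is a real place $v_0$ with
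$j_{v_0}\leq n-2k$. By Proposition \ref{P:gap}, $\pi_{v_0}$ is a theta lift from
$\OO(2k,0)$. By Proposition \ref{P:rank}, $\pi\cong\theta_n(\sigma)$ for a
unique pair $(X,\sigma)$, and $X$ has signature $(2k,0)$ at $v_0$. In
particular $X$ has dimension $2k$ and is anisotropic. By \eqref{E:summand},
\[
   H^j(k)\cong\bigoplus_XH^j(\cA_X^2)\cong
   \bigoplus_X\theta_n\big(H^{N(X)-j}(X)\big),
\]
where $X$ runs over the spaces of dimension $2k$ that are positive definite at
some real place.

These include all the spaces with $q(X)<d$. The term of $X$ vanishes unless
$0\leq N(X)-j\leq\dim D_X=\sum p_vq_v$, and
\[
   N(X)-\sum_vp_vq_v=\sum_vq_v\Big(n-2k+\frac{q_v+1}2\Big).
\]
So the term of $X$ can be non-zero only if
\begin{equation}\label{E:window}
   q(X)\,(n-2k+1)\leq j\leq q(X)\,n .
\end{equation}
Thus the spaces with $q(X)\geq d$ do not contribute.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:hyperbolic}]
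We have $n<2(n-2k+1)$, so Theorem \ref{T:main} applies to every $j\leq n$. By
\eqref{E:window}, no space contributes for $0<j\leq n-2k$, and only those with
$q(X)=1$ contribute for $n-2k<j\leq n$. For these $N(X)=n$.

For the last assertion, Proposition \ref{P:rank}(1) shows that an irreducible
constituent $\theta_n(\sigma_f)$ determines $\sigma_f$ and the spaces $X_v$ at
all finite places. These determine the discriminant of $X$. When $q(X)=1$, the
signs of the discriminant show at which real place $X$ is indefinite. So $X$ is
determined, by the Hasse--Minkowski theorem. The multiplicity of $\sigma_f$ in
$H^i(X)$ is therefore that of $\theta_n(\sigma_f)$ in $H^{n-i}(k)$.
\end{proof}


\subsection{A remark on the first non-zero degree}


For every $F$, including $\Q$, Theorem \ref{T:main} and \eqref{E:window} show
that $H^j(k)=0$ for $0<j\leq n-2k$ when $n\geq6k+13$. This range is exact: we
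have $H^{n-2k+1}(k)\neq0$ whenever $n>2k$.

To see this, take any $X$ of dimension $2k$ with $q(X)=1$, isotropic or not. At
the indefinite place the one-dimensional representation
$\sigma_v=\epsilon\otimes\bigwedge^{2k-1}(\fo/\mathfrak l)$ of the component
group satisfies $H^{2k-1}(\fo,L;\sigma_v\otimes\epsilon)\neq0$. The characters
of the component group are generated by the determinant and the sign of the
spinor norm. Compose the global spinor norm with a quadratic Hecke character of
prescribed signs, and multiply by the determinant at a suitable set of places
of even cardinality. This gives an automorphic character $\sigma$ of
$\OO(X,\A)$ with the component $\sigma_v$ and trivial components at the other
real places. The quotient $\OO(X,F)\backslash\OO(X,\A)$ has finite volume if we
choose $X$ not to be the hyperbolic plane, so $\sigma$ is discrete. By
Proposition \ref{P:rank}(3) so is $\theta_n(\sigma)$. By Proposition
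\ref{P:local} it contributes to $H^{n-2k+1}_{(2)}(k)$, and this space injects
into $H^{n-2k+1}(k)$ by Proposition \ref{P:Eisenstein}.


\appendix
\section{Proof of Theorem \ref{T:L2}}\label{S:L2}


\begin{proof}[Proof of Theorem \ref{T:L2}]
By the K\"unneth formula there are integers $j_v$ with sum $j$ such that
$H^{j_v}(\pi_v)\neq0$ at every real place. At some place we have
$12j_v\leq n(n-6k-1)$, and there $\pi_v$ is singular by Proposition
\ref{P:singular}. By Proposition \ref{P:rank}(3), $\pi\cong\theta_n(\sigma)$
with $\dim X<n$, and $\sigma$ is automorphic because
$m(\sigma)\geq m_{\disc}(\pi)>0$.

Every real component of $\pi$ is now singular, so Lemma \ref{L:infinitesimal}
applies to each of them. It gives $\dim X=2k+2e$ with $e\geq0$. It also shows
that the infinitesimal character of $\sigma_v$ is
$\rho+(b,\dots,b,0,\dots,0)$, where $b=n-2k-e+1>0$ is repeated $e$ times. This
is the infinitesimal character of a finite-dimensional representation. By the
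theorem of Salamanca-Riba \cite{SR}, an irreducible unitary representation of
the identity component with such an infinitesimal character is one of the
modules $A_{\fq}(\lambda)$. By \cite{VZ} it has non-zero relative Lie algebra
cohomology with the corresponding coefficients.
\end{proof}


\end{document}
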